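\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Thm]{Example}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\e}{\varepsilon}
\newcommand{\nuL}{\nu^{\mathrm{L}}}
\newcommand{\tv}{\tau^{\mathrm{val}}}

\begin{document}
\setcounter{tocdepth}{1}
\title[Monge-Amp\`ere masses and valuations]{Monge-Amp\`ere masses and valuations: an exact formula and sharp thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Favre and Jonsson computed the mass at the origin of $dd^cu\wedge dd^cv$ in $\C^2$ in terms of valuations, when $v$ is a weight with H\"older continuous exponential. We give an exact formula for this mass whenever the product is defined. It is the sum of their valuative term and a defect, which measures the concentration of mutual energy near the diagonal. The defect vanishes for every $u$ as soon as $\nabla v\in L^p$ for some $p>2$, while every weight has its gradient in $L^2$. In $\C^n$, a weight with gradient in $L^p$, $p>2n-2$, defines a generalized Lelong number that is an average of valuations, and it satisfies the zero mass conjecture and Demailly's conjecture on residual masses. All three statements fail for $p=2n-2$. We also determine the moduli of continuity that can replace the H\"older condition.
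\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
The intersection multiplicity of two plane curve germs can be computed from valuations. In~\cite{FJ}, Favre and Jonsson asked how far this extends to plurisubharmonic (psh) functions. They attached to a psh germ $u$ at the origin of $\C^2$ a positive measure $\rho_u$ on the valuative tree $\cV$, and proved the identity
\begin{equation}\tag{$*$}\label{star}
dd^cu\wedge dd^cv\,\{0\}=\rho_u\cdot\rho_v:=\iint_{\cV\times\cV}\mu\cdot\nu\,d\rho_u(\mu)\,d\rho_v(\nu)
\end{equation}
for all $u$ when $v$ is a psh weight and $e^v$ is H\"older continuous~\cite[Theorem~8.7]{FJ}. The generalized Lelong number defined by $v$ is then an average of valuations. They conjectured that~\eqref{star} holds whenever neither current charges a curve.

Boucksom, Favre and Jonsson~\cite{BFJ} extended the theorem to tame weights in any dimension. By Demailly's comparison theorem it passes to the asymptotically analytic weights of Rashkovskii~\cite{R1}. All these weights are squeezed between analytic singularities. For a maximal weight, Rashkovskii also characterized by means of Green functions the convergence of the residual masses of the Demailly approximants~\cite[Theorem~B]{R1}. Demailly had conjectured that this convergence holds for every isolated singularity. C.~Li~\cite{CL} disproved this, and with it the conjecture of Favre and Jonsson.

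Recently L.~Li and Xia~\cite{LX} found a weight with zero Lelong number and positive residual mass, refuting the zero mass conjecture of Guedj and Rashkovskii. That conjecture is known to hold under a finite \L ojasiewicz exponent~\cite{R2}, under circular symmetry~\cite{LL,HLX}, and under a finite log truncated threshold~\cite{DLLWZ}; see~\cite{LX} for further cases. A decomposition of the local Cegrell class that splits off the germs with zero Lelong number is given in~\cite{Ph}.

Two questions remain. What is the difference between the two sides of~\eqref{star}? How much regularity makes it vanish?

\smallskip
We answer the first question with no regularity assumption. Let $\sigma_u,\sigma_v$ be the trace measures of $dd^cu,dd^cv$. The product $dd^cu\wedge dd^cv$ is admissible exactly when the mutual energy $\iint|z-w|^{-2}d\sigma_u\,d\sigma_v$ is finite near the origin. Put $\omega_r=\frac12dd^c\log(|z|^2+r^2)$ and $\mu_r=dd^cu\wedge\omega_r$. For every admissible product we prove (Theorem~\ref{T-plane})
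\[
dd^cu\wedge dd^cv\,\{0\}=\rho_u\cdot\rho_v+\lim_{N\to\infty}\lim_{r\to0}\frac1{2\pi|\log r|}\iint_{|z-w|<r^N}\frac{d\sigma_v(w)\,d\mu_r(z)}{|z-w|^2}.
\]
Thus the valuations account for the energy at distances that are powers of $r$, and they miss exactly the energy at smaller distances. We call the last term the \emph{defect}.

As for the second question, it follows that~\eqref{star} holds as soon as
\[
\iint|z-w|^{-2-\e}\,d\sigma_u(z)\,d\sigma_v(w)<\infty\quad\text{for some }\e>0.
\]
It holds for \emph{every} $u$ if $\nabla v\in L^p$ for some $p>2$. Here $v$ need not be continuous or have an isolated singularity, and it is not compared with any analytic singularity from below. At the endpoint $p=2$, which covers all weights, we give a necessary and sufficient condition on $\nabla v$ for~\eqref{star} to hold against all psh $u$ with $\nabla u\in L^2$ (Theorem~\ref{T-energy}).

The exact formula extends to $\C^n$ (Theorem~\ref{T-n}). The mass of $dd^cu_1\wedge\dots\wedge dd^cu_n$ at the origin is the valuative one if $u_1$ is arbitrary and $\nabla u_j\in L^{p_j}$ with $p_j>2j-2$ for $j\ge2$. We obtain a class of weights, strictly containing the asymptotically analytic ones, whose generalized Lelong numbers are averages of valuations (Corollary~\ref{C-av}). We also obtain the zero mass conjecture and Demailly's conjecture in $W^{1,p}$ for $p>2n-2$ (Corollary~\ref{C-zero}).

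These thresholds are optimal. In each dimension we build a weight in $W^{1,2n-2}$ with zero Lelong number and positive residual mass (Theorem~\ref{T-ex}). The same example determines which kernels can replace $|z-w|^{-2-\e}$, and which moduli of continuity can replace the H\"older condition (Corollary~\ref{C-sharp}). It uses the mechanism discovered by Li and Xia; the new point is the control of regularity.

\smallskip
The article is organized as follows. Section~\ref{S-psh} collects what we need on currents and valuations. As in~\cite{FJ}, the link between the two is Demailly's approximation. In Section~\ref{S-defect} we compute the defect for a current of bidimension $(1,1)$, by writing the mass at the origin as a growth rate in $r$ and averaging the potential over spheres of radius $r^N$. The intersection formulas are derived in Section~\ref{S-inter}. Section~\ref{S-energy} expresses the defect through gradients, and Section~\ref{S-sharp} contains the examples.

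\section{Plurisubharmonic functions and valuations}\label{S-psh}
We work near the origin of $\C^n$, $n\ge2$, with $dd^c=\frac i\pi\partial\bar\partial$. All currents are positive and closed. Psh functions are not identically $-\infty$ and, after adding constants, are taken negative. We write $B_r$ for the ball of radius $r$ about the origin, and $B$ for a small such ball; all objects are defined near the closure of $3B$. A \emph{weight} is a psh function $\varphi$ with $e^\varphi$ continuous and $\varphi^{-1}(-\infty)=\{0\}$. Its generalized Lelong number is $\nu_\varphi(u)=dd^cu\wedge(dd^c\varphi)^{n-1}\{0\}$. For background see~\cite[Chapter~III]{De}.

\subsection{Spherical means}
Let $\beta=\frac i2\sum dz_j\wedge d\bar z_j$. A current $T$ of bidimension $(q,q)$ has trace measure $\sigma_T=T\wedge\beta^q/q!$. By Lelong's monotonicity theorem,
\begin{equation}\label{e-lelong}
\sigma_T(B(z,t))\le Ct^{2q}
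\end{equation}
for $z\in2B$ and small $t$. For $v$ psh put $\sigma_v=\sigma_{dd^cv}=\frac1{2\pi}\Delta v$, and let $v_\delta(z)$ be the mean of $v$ on the sphere with center $z$ and radius $\delta$. The function $v_\delta$ is continuous and psh, and it decreases to $v$ as $\delta\to0$. The Riesz representation gives
\begin{equation}\label{e-riesz}
v_\delta(z)-v(z)=c_n\int_{|z-w|<\delta}\left(|z-w|^{2-2n}-\delta^{2-2n}\right)d\sigma_v(w),
\end{equation}
with $c_2=1/2\pi$. By~\eqref{e-lelong}, $\delta\,\partial_\delta v_\delta$ is bounded. So on $B$, for small $\delta,\delta'$,
\begin{equation}\label{e-lip}
|v_\delta-v_{\delta'}|\le C|\log(\delta/\delta')|\qquad\text{and}\qquad v_\delta\ge C\log\delta.
\end{equation}

We also use means with a variable radius, in the spirit of Kiselman~\cite{Ki}. For an integer $N\ge2$ set
\[
v^{[N]}(z)=v_{|z|^N}(z).
\]
The function $(z,\zeta)\mapsto v_{|\zeta|}(z)$ is psh, being the mean of $v(z+\zeta\xi)$ over unit vectors $\xi$. Hence $v^{[N]}$ is upper semicontinuous, and it is the maximum of the psh functions $v_{|\ell(z)|^N}(z)$ over linear forms $\ell$ of norm one. So $v^{[N]}$ is psh. It decreases with $N$ and dominates $v$.

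\subsection{Intersection of currents}
Let $T$ have bidimension $(q,q)$ with $q\ge1$. The pair $(T,v)$ is \emph{admissible} if $v\in L^1(\sigma_T)$ near the origin. Then $dd^cv\wedge T:=dd^c(vT)$ is a positive closed current. When $q=1$ we put
\[
\tau(T,v)=dd^cv\wedge T\,\{0\}.
\]
Thus $\tau(T,\log|z|)$ is the Lelong number $\nuL(T)$. The first lemma is a simple case of the Oka inequality of~\cite{FS}.

\begin{Lemma}\label{L-oka}
If $v$ is $\sigma_T$-integrable on compact subsets of $B\setminus\{0\}$, then $(T,v)$ is admissible.
\end{Lemma}
\begin{proof}
Replacing $T$ by $T\wedge\beta^{q-1}$, we may assume $q=1$. Take a smooth $\chi\ge0$, compactly supported in $B$ and equal to $|z|^2$ on a smaller ball $B'$. For $\tilde v=\max\{v,-m\}$,
\[
0\le\int\tilde v\,T\wedge dd^c\chi\le-\frac2\pi\int_{B'}|\tilde v|\,d\sigma_T+C\int_{\operatorname{supp}\chi\setminus B'}|v|\,d\sigma_T.
\]
Let $m\to\infty$.
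\end{proof}

Put $L_r=\frac12\log(|z|^2+r^2)$ and $\omega_r=dd^cL_r$. Then
\begin{equation}\label{e-omega}
0<\omega_r\le\frac{\beta}{\pi(|z|^2+r^2)},\qquad\text{and}\qquad\omega_r\ge\frac\beta{4\pi r^2}\ \text{ on }B_r.
\end{equation}
The next lemma is a variant of the Lelong-Jensen formula.

\begin{Lemma}\label{L-growth}
Let $(T,v)$ be admissible. If $q=1$, the measures $\mu_r=T\wedge\omega_r$ have bounded mass on $B$, and
\begin{equation}\label{e-growth}
\tau(T,v)=\lim_{r\to0}\frac1{\log r}\int_Bv\,d\mu_r.
\end{equation}
For any $q\ge1$ we have $\int_{B_r}|v|\,d\sigma_T=O(r^2|\log r|)$.
\end{Lemma}
\begin{proof}
Let $q=1$, and let $\chi$ be a cutoff function supported in $B$ and equal to $1$ near $0$. Outside a neighborhood of the origin, $L_r$ is bounded in $C^2$ uniformly in $r$. Hence
\[
\int\chi L_r\,dd^c(vT)=\int vT\wedge dd^c(\chi L_r)=\int_Bv\,d\mu_r+O(1).
\]
The case $v=-1$ bounds $\mu_r(B)$. The functions $\chi L_r/\log r$ are uniformly bounded and tend pointwise to the indicator function of $\{0\}$. This gives~\eqref{e-growth}. The last assertion follows from~\eqref{e-growth} for $T\wedge\beta^{q-1}$ and~\eqref{e-omega}.
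\end{proof}

In particular $\tau(T,\cdot)$ is \emph{monotone}: $v\le v'+O(1)$ implies $\tau(T,v)\ge\tau(T,v')$.

Let $\cA$ be the set of functions $\psi=c\log|f|$, where $c>0$ and $f$ is a tuple of holomorphic germs with no common zero outside the origin. Bounded $\psi$ are allowed. By the Nullstellensatz $|f|\ge C^{-1}|z|^M$ for some $M$. So $\psi$ is smooth outside the origin, and its first and second derivatives are bounded by a power of $1/|z|$. For $\psi_j\in\cA$ we set
\[
\tau(T;\psi_1,\dots,\psi_q)=dd^c\psi_q\wedge\dots\wedge dd^c\psi_1\wedge T\,\{0\}.
\]
This is defined by Lemma~\ref{L-oka}. It is symmetric in the $\psi_j$~\cite[III.4]{De}, hence homogeneous and monotone in each of them.

\begin{Lemma}\label{L-comm}
Let $(T,v)$ be admissible, let $\psi_2,\dots,\psi_q\in\cA$, and put $R=dd^c\psi_q\wedge\dots\wedge dd^c\psi_2\wedge T$. Then $\sigma_R\le C|z|^{-M}\sigma_T$ outside the origin for some $M$, the pair $(R,v)$ is admissible, and
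\[
\tau(R,v)=\tau(dd^cv\wedge T;\psi_2,\dots,\psi_q).
\]
\end{Lemma}
\begin{proof}
We may assume $q\ge2$. The bound on $\sigma_R$ is clear, and admissibility follows from Lemma~\ref{L-oka}. The two measures $dd^c(vR)$ and $dd^c\psi_q\wedge\dots\wedge dd^c\psi_2\wedge dd^c(vT)$ agree outside the origin, where the $\psi_j$ are smooth. Let $\chi$ be a cutoff function equal to $1$ near $0$. Since $dd^c\chi$ vanishes near $0$, integration by parts shows that both measures give $\chi$ the integral $\int vR\wedge dd^c\chi$. So they have the same atom.
\end{proof}

\subsection{Demailly approximation}
Let $\cJ(kv)$ be the ideal of germs $f$ such that $|f|^2e^{-2kv}$ is integrable near $0$, and let $f_k$ be a tuple of generators. The $k$-th Demailly approximant of $v$ equals $\frac1k\log|f_k|+O(1)$, and near the origin
\begin{equation}\label{e-dem}
v-C_k\le\frac1k\log|f_k|\le v_\delta+\frac nk\log\frac1\delta+C_k
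\end{equation}
for small $\delta$. The first inequality is Demailly's consequence of the Ohsawa-Takegoshi theorem~\cite[Theorem~4.2]{DK}. For the second, bound $\log|f_k|^2$ at $z$ by its mean on $B(z,\delta)$, and write it as $\log(|f_k|^2e^{-2kv})+2kv$. By concavity of the logarithm the first term has mean at most $\log(C_k\delta^{-2n})$. The mean of $v$ on the ball is at most $v_\delta(z)$.

Let $\cA(v)=\{\psi\in\cA\ ;\ v\le\psi+O(1)\}$. By~\eqref{e-dem} it contains
\[
v^{(k)}=\frac1{2k}\log\left(|f_k|^2+|z|^{2k^2}\right).
\]

\begin{Lemma}\label{L-approx}
Let $\psi\in\cA(v)$ and $N\ge2$.
\begin{itemize}
\item[(i)] If $N$ is large, then $v^{[N]}\le\psi+O(1)$.
\item[(ii)] For fixed $N$ and large $k$, $v^{(k)}+\frac{nN}k\log|z|\le v^{[N]}+O(1)$.
\item[(iii)] There is $C$ such that $v^{(k)}\le(1-C/k)\psi+O(1)$ for large $k$.
\end{itemize}
\end{Lemma}
\begin{proof}
Write $\psi=c\log|f|$. For $N$ large and $|w|\le|z|^N$ we have $|f(z+w)|\le|f(z)|+C|z|^N\le C'|f(z)|$. This gives~(i). For~(ii), take $\delta=|z|^N$ in~\eqref{e-dem}, and note that $k\log|z|\le v^{[N]}$ for $k\ge CN$ by~\eqref{e-lip}. Assertion~(iii) is trivial if $\psi$ is bounded. Otherwise $\psi\le c\log|z|+O(1)$, and (i) and~(ii) give~(iii) with $C=nN/c$.
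\end{proof}

By~(iii), if $\Lambda\ge0$ is a function on $\cA^s$ that is homogeneous and monotone in each variable, then
\begin{equation}\label{e-cof}
\sup\{\Lambda(\psi_1,\dots,\psi_s)\ ;\ \psi_j\in\cA(u_j)\}=\lim_{k\to\infty}\Lambda(u_1^{(k)},\dots,u_s^{(k)}).
\end{equation}

\subsection{Valuative intersection numbers}
Let $\cV$ be the compact space of valuations $\nu$ on $\mathcal O_0$, with values in $[0,\infty]$, normalized by $\nu(\fm)=1$. For $\psi=c\log|f|\in\cA$ put $\nu(\psi)=c\min_i\nu(f_i)$, the minimum being over the components of $f$. This is continuous in $\nu$, and it is monotone in $\psi$ by the valuative criterion for integral closure. For $v$ psh,
\[
\nu(v)=\sup_{\psi\in\cA(v)}\nu(\psi)=\lim_{k\to\infty}\nu(v^{(k)})
\]
is the value of $\nu$ on $v$ in the sense of~\cite{FJ,BFJ}; see~\cite[Proposition~3.12]{FJ}. We define
\[
\langle u_1,\dots,u_n\rangle=\sup_{\psi_j\in\cA(u_j)}\tau(1;\psi_1,\dots,\psi_n).
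\]
By~\eqref{e-cof} this is the limit of $k^{-n}$ times the mixed multiplicity of the ideals $\cJ(ku_j)+\fm^{k^2}$. Up to sign, it is the valuative intersection number of~\cite{BFJ}. If some $u_j$ has zero Lelong number, then all elements of $\cA(u_j)$ are bounded and $\langle u_1,\dots,u_n\rangle=0$.

For $T$ of bidimension $(1,1)$ we put
\[
\tv(T,v)=\sup_{\psi\in\cA(v)}\tau(T,\psi).
\]
Suppose $n=2$. Then $\rho_u\cdot\rho_v=\int\nu(v)\,d\rho_u(\nu)$ by~\cite[Section~5.4]{FJ}. Moreover $\tau(dd^cu,\psi)=\int\nu(\psi)\,d\rho_u(\nu)$ for every psh $u$ and $\psi\in\cA$, by~\cite[Proposition~8.2]{FJ}. Fatou's lemma along the sequence $v^{(k)}$ therefore gives
\begin{equation}\label{e-tree}
\tv(dd^cu,v)=\rho_u\cdot\rho_v.
\end{equation}

\section{The defect}\label{S-defect}
The following result is the basis of everything else.

\begin{Thm}\label{T-defect}
Let $(T,v)$ be admissible, with $T$ of bidimension $(1,1)$. For each $N\ge2$ the limit
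\[
D_N(T,v)=\lim_{r\to0}\frac1{|\log r|}\int_B(v_{r^N}-v)\,T\wedge\omega_r
\]
exists and equals $\tau(T,v)-\tau(T,v^{[N]})$. As $N\to\infty$ it decreases to a number $D(T,v)\ge0$, and
\[
\tau(T,v)=\tv(T,v)+D(T,v).
\]
\end{Thm}

\subsection{Proof of Theorem~\ref{T-defect}}
Write $\mu_r=T\wedge\omega_r$. By~\eqref{e-growth} for $v$ and $v^{[N]}$, the first assertion follows once we show that
\[
I:=\limsup_{r\to0}\frac1{|\log r|}\int_B|v_{r^N}-v^{[N]}|\,d\mu_r
\]
vanishes. The integrand is at most $|v|$, and $\mu_r\le C\sigma_T$ outside any neighborhood of $0$. Hence $I$ does not change when $B$ shrinks. By~\eqref{e-lip} the integrand is also at most $CN$ times
\[
\Bigl|\log\frac{|z|}r\Bigr|=\log|z|+|\log r|+2\log^+\frac r{|z|},
\]
with $C$ independent of the shrinking of $B$. By~\eqref{e-omega} and~\eqref{e-lelong},
\[
\int\log^+\frac r{|z|}\,d\mu_r\le\frac1{\pi r^2}\int_0^r\sigma_T(B_t)\frac{dt}t=O(1).
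\]
The measures $\mu_r$ converge weakly to $\mu_0=dd^c\log|z|\wedge T$. Applying~\eqref{e-growth} to $\log|z|$, we get
\[
I\le CN\left(\mu_0(\overline B)-\mu_0\{0\}\right).
\]
The right side tends to $0$ as $B$ shrinks, so $I=0$.

By monotonicity, $\tau(T,v^{[N]})$ increases with $N$. By Lemma~\ref{L-approx}~(i) its limit is at least $\tv(T,v)$. By Lemma~\ref{L-approx}~(ii), for large $k$,
\[
\tau(T,v^{[N]})\le\tau(T,v^{(k)})+\frac{nN}k\nuL(T).
\]
Letting $k\to\infty$ gives $\tau(T,v^{[N]})\le\tv(T,v)$. So the limit is $\tv(T,v)$.\qed

\subsection{Moderate pairs}
We return to currents of any bidimension $(q,q)$ with $q\ge1$.

\begin{Def}
An admissible pair $(T,v)$ is \emph{moderate} if there are a ball $B$, a number $\e>0$ and a sequence $\delta\to0$ along which
\[
\int_B(v_\delta-v)\,d\sigma_T=O(\delta^\e).
\]
\end{Def}

\begin{Cor}\label{C-mod}
If $q=1$ and $(T,v)$ is moderate, then $D(T,v)=0$.
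\end{Cor}
\begin{proof}
Fix $N\ge2/\e$ and put $r=\delta^{1/N}$, with $\delta$ in the given sequence. By~\eqref{e-omega}, $\int_B(v_\delta-v)\,T\wedge\omega_r\le Cr^{-2}\delta^\e\le C$. The limit defining $D_N(T,v)$ exists, so it is zero.
\end{proof}

The condition only has to be checked away from the origin.

\begin{Lemma}\label{L-away}
Suppose that for some $\e>0$, along a sequence $\delta\to0$,
\[
\int_{B\setminus B_{\delta^\e}}(v_\delta-v)\,d\sigma_T=O(\delta^\e).
\]
Then $(T,v)$ is admissible and moderate. In particular, if $(T,v)$ is moderate, so is the pair $(R,v)$ of Lemma~\ref{L-comm}.
\end{Lemma}
\begin{proof}
As $v_\delta$ is bounded, admissibility follows from Lemma~\ref{L-oka}. Since $0\le v_\delta-v\le|v|$, Lemma~\ref{L-growth} bounds the integral over $B_{\delta^\e}$ by $O(\delta^{2\e}|\log\delta|)$. This proves the first claim. If $(T,v)$ is moderate with exponent $\e$, the bound $\sigma_R\le C|z|^{-M}\sigma_T$ shows that $(R,v)$ satisfies the hypothesis with exponent $\e/(M+1)$.
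\end{proof}

\subsection{Criteria}
\begin{Prop}\label{P-crit}
The pair $(T,v)$ is admissible and moderate in each of the following cases.
\begin{itemize}
\item[(a)] $\iint_{B\times B}|z-w|^{2-2n-\e}\,d\sigma_v(w)\,d\sigma_T(z)<\infty$ for some $\e>0$.
\item[(b)] $|z|^M\nabla v\in L^p$ near $0$, for some $M\ge0$ and $p>\max\{1,2n-2q\}$.
\item[(c)] $v$ is a weight, and there are $\alpha>0$ and a sequence $\delta\to0$ along which $|e^{v(z)}-e^{v(w)}|\le C\delta^\alpha$ for all $z,w$ near $0$ with $|z-w|\le\delta$.
\end{itemize}
\end{Prop}
Condition~(a) always holds for $T=1$. Conditions~(b) and~(c) involve $T$ only through its dimension. For~(b) we use a trace inequality of a classical type; compare~\cite{Ad}.

\begin{Lemma}\label{L-trace}
For any Borel set $E\subset B$ and small $\delta$,
\[
\int_E(v_\delta-v)\,d\sigma_T\le\int_{E+B_\delta}|\nabla v|\,K_\delta\,dV,
\]
where $K_\delta\ge0$ depends only on $T$, $B$ and $\delta$. For $\max\{1,2n-2q\}<p<\infty$ and $p'=p/(p-1)$,
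\[
\|K_\delta\|_{p'}\le C_T\,C(p)\,\delta^{1-(2n-2q)/p},
\]
with $C_T$ independent of $p$ and $C(p)$ independent of $T$.
\end{Lemma}
\begin{proof}
For $0<t<\delta$, radial integration gives
\[
v_\delta(z)-v_t(z)\le c\int_{t<|z-w|<\delta}|\nabla v(w)|\,|z-w|^{1-2n}\,dV(w),
\]
where $c$ depends only on $n$. This is clear for smooth $v$, and follows in general by convolution, since $v\in W^{1,1}_{\mathrm{loc}}$. Letting $t\to0$ and using Fubini's theorem, we get the first claim with
\[
K_\delta(w)=c\int_{B\cap B(w,\delta)}|z-w|^{1-2n}\,d\sigma_T(z).
\]
The function $h_t(w)=\sigma_T(B\cap B(w,t))$ satisfies $\|h_t\|_\infty\le C_Tt^{2q}$ and $\|h_t\|_1\le C_Tt^{2n}$. Hence $\|h_t\|_{p'}\le C_Tt^{2n-(2n-2q)/p}$. Finally $K_\delta\le C\sum t^{1-2n}h_t$, the sum being over $t=2^{-i}\delta$, $i\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-crit}]
In case~(a), \eqref{e-riesz} bounds the integral of $v_\delta-v$ over a smaller ball by $C\delta^\e$.

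In case~(b) we may assume $p<\infty$. Put $\alpha=1-(2n-2q)/p$ and $\e=\alpha/(M+2)$. Apply Lemma~\ref{L-trace} to $E=B\setminus B_{\delta^\e}$. Since $|w|\ge\delta^\e/2$ on $E+B_\delta$, the integral is $O(\delta^{\alpha-M\e})=O(\delta^\e)$. Lemma~\ref{L-away} applies.

In case~(c) fix $k>4n/\alpha$. The multiplier ideal sheaf of $kv$ is coherent and trivial outside the origin. So $|f_k|^{1/k}\ge C^{-1}|z|^M$ for some $M\ge1$. Put $\e=\alpha/4M$. For $|z|\ge\delta^\e$, \eqref{e-dem} gives $e^{v_\delta(z)}\ge C^{-1}\delta^{\alpha/2}$. For $\delta$ in the given sequence we also have $e^v\ge e^{v_\delta}-C\delta^\alpha$. Hence $v_\delta-v=O(\delta^{\alpha/2})$ on $B\setminus B_{\delta^\e}$, and Lemma~\ref{L-away} applies again.
\end{proof}

\section{Intersection formulas}\label{S-inter}
\subsection{The planar case}
\begin{Thm}\label{T-plane}
Let $u,v$ be psh near $0\in\C^2$, with $dd^cu\wedge dd^cv$ admissible, and put $\mu_r=dd^cu\wedge\omega_r$. Then
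\begin{equation}\label{e-plane}
dd^cu\wedge dd^cv\,\{0\}=\rho_u\cdot\rho_v+\lim_{N\to\infty}\lim_{r\to0}\frac1{2\pi|\log r|}\iint\limits_{z\in B,\ |z-w|<r^N}\frac{d\sigma_v(w)\,d\mu_r(z)}{|z-w|^2}.
\end{equation}
Each of the following conditions implies that the product is admissible and that~\eqref{star} holds:
\begin{itemize}
\item[(a)] $\iint_{B\times B}|z-w|^{-2-\e}\,d\sigma_u\,d\sigma_v<\infty$ for some $\e>0$;
\item[(b)] $|z|^M\nabla v\in L^p$ for some $M\ge0$ and $p>2$;
\item[(c)] $v$ is a weight and $e^v$ is H\"older continuous along a sequence of scales, as in Proposition~\ref{P-crit}~(c).
\end{itemize}
\end{Thm}
\begin{proof}
Apply Theorem~\ref{T-defect} to $T=dd^cu$, and use~\eqref{e-tree} and~\eqref{e-riesz}. The term $\delta^{-2}\sigma_v(B(z,\delta))$ in~\eqref{e-riesz} is bounded, and so is $\mu_r(B)$. This term therefore disappears after division by $|\log r|$, which proves~\eqref{e-plane}. The rest is Proposition~\ref{P-crit} and Corollary~\ref{C-mod}.
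\end{proof}

\subsection{Higher dimensions}
\begin{Thm}\label{T-n}
Let $u_1,\dots,u_n$ be psh near $0\in\C^n$. Put $T_0=1$ and $T_j=dd^cu_j\wedge T_{j-1}$, assuming that each pair $(T_{j-1},u_j)$ is admissible. Let
\[
R_{j,k}=dd^cu_n^{(k)}\wedge\dots\wedge dd^cu_{j+1}^{(k)}\wedge T_{j-1}.
\]
Then
\[
T_n\{0\}=\langle u_1,\dots,u_n\rangle+\sum_{j=2}^n\lim_{k\to\infty}D(R_{j,k},u_j).
\]
If all the pairs $(T_{j-1},u_j)$ are moderate, then $T_n\{0\}=\langle u_1,\dots,u_n\rangle$. They are admissible and moderate if, for each $j\ge2$, either $|z|^M\nabla u_j\in L^{p_j}$ with $M\ge0$ and $p_j>2j-2$, or $u_j$ satisfies Proposition~\ref{P-crit}~(c).
\end{Thm}
\begin{proof}
For $0\le j\le n$ set
\[
s_j=\sup\{\tau(T_j;\psi_{j+1},\dots,\psi_n)\ ;\ \psi_i\in\cA(u_i)\}.
\]
Thus $s_n=T_n\{0\}$ and $s_0=\langle u_1,\dots,u_n\rangle$. Let $j\ge1$. By Lemma~\ref{L-comm} and~\eqref{e-cof}, $\tau(R_{j,k},u_j)\to s_j$. On the other hand,
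\[
\tau(T_{j-1};u_j^{(k)},\dots,u_n^{(k)})\le\tv(R_{j,k},u_j)\le s_{j-1},
\]
so $\tv(R_{j,k},u_j)\to s_{j-1}$ by~\eqref{e-cof}. Theorem~\ref{T-defect} now shows that $s_{j-1}\le s_j$, so that all the $s_j$ are finite, and that
\[
s_j-s_{j-1}=\lim_{k\to\infty}D(R_{j,k},u_j).
\]
If $(T_{j-1},u_j)$ is moderate, so is $(R_{j,k},u_j)$ by Lemma~\ref{L-away}, and this limit is zero by Corollary~\ref{C-mod}. This is always the case for $j=1$. The last assertion is Proposition~\ref{P-crit} with $q=n-j+1$.
\end{proof}

\subsection{Averages of valuations}
Call a weight $\varphi$ \emph{good} if $|z|^M\nabla\varphi\in L^p$ for some $M\ge0$ and $p>2n-2$, or if it satisfies Proposition~\ref{P-crit}~(c). Unbounded elements of $\cA$ are good. So the next result includes all tame and all asymptotically analytic weights.

\begin{Cor}\label{C-av}
Let $\varphi$ be a good weight on $\C^n$. More generally, let $\varphi$ be a weight such that for each $\eta>0$ there is a good weight $\varphi'$ with $(1+\eta)\varphi'+O(1)\le\varphi\le(1-\eta)\varphi'+O(1)$. Then there is a finite positive measure $\rho$ on $\cV$ such that, for every psh function $u$,
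\[
\nu_\varphi(u)=\langle u,\varphi,\dots,\varphi\rangle=\int_\cV\nu(u)\,d\rho(\nu).
\]
\end{Cor}
\begin{proof}
For a good weight, the first equality is Theorem~\ref{T-n}. It extends to the general case, because passing from $\varphi'$ to $\varphi$ multiplies each side by a factor between $(1-\eta)^{n-1}$ and $(1+\eta)^{n-1}$. For $\nu_\varphi$ this is Demailly's comparison theorem~\cite[Theorem~III.7.1]{De}.

For the second equality we use the analytic case of the theorem of~\cite{BFJ}. It gives positive measures $\rho_k$ on $\cV$ with
\[
\tau(1;\psi,\varphi^{(k)},\dots,\varphi^{(k)})=\int\nu(\psi)\,d\rho_k\qquad\text{for all }\psi\in\cA.
\]
Taking $\psi=\log|z|$ shows that their masses are at most $\nu_\varphi(\log|z|)$. Let $\rho$ be a weak cluster point. Since $\nu(\psi)$ is continuous in $\nu$, \eqref{e-cof} gives
\[
\int\nu(\psi)\,d\rho=\sup_{\psi_j\in\cA(\varphi)}\tau(1;\psi,\psi_2,\dots,\psi_n).
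\]
Take the supremum over $\psi\in\cA(u)$. On the left we obtain $\int\nu(u)\,d\rho$, by Fatou's lemma along $u^{(k)}$.
\end{proof}

\begin{Cor}\label{C-zero}
Let $v$ be psh near $0\in\C^n$ with $\nabla v\in L^p$ for some $p>2n-2$. Then $(dd^cv)^n$ is defined inductively, and its mass at the origin is $\langle v,\dots,v\rangle$. This mass is zero if $v$ has zero Lelong number. If $v$ is locally bounded outside the origin, it is the limit of the residual masses of the Demailly approximants.
\end{Cor}
\begin{proof}
Only the last claim is not contained in Theorem~\ref{T-n}. In that case $\frac1k\log|f_k|$ belongs to $\cA(v)$ and lies below $v^{(k)}$. So its residual mass lies between that of $v^{(k)}$ and $\langle v,\dots,v\rangle$, and~\eqref{e-cof} concludes.
\end{proof}

\begin{Example}
Choose points $a_j$ with $|a_j|=2^{-j}$, and set
\[
\varphi=\log|z|+\sum_{j\ge1}2^{-j}\max\{\log|z-a_j|,-4^j\}.
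\]
This is a weight with gradient in $L^p$ for all $p<2n$, so it is good. Since $\varphi(a_j)\le-2^j$, it satisfies no bound $\varphi\ge M\log|z|+O(1)$. Hence it is not asymptotically analytic.
\end{Example}

\section{The defect as an energy}\label{S-energy}
In this section $n=2$, and we write $D(u,v)=D(dd^cu,v)$, and likewise for $D_N$ and $\tau$. We consider psh functions in $W^{1,2}$. By B\l ocki's theorem~\cite{Bl} these form the domain of the Monge-Amp\`ere operator, and they include all weights.

\begin{Thm}\label{T-energy}
Let $u,v$ be psh functions in $W^{1,2}$ near $0\in\C^2$, and put
\[
E_{N,r}(u,v)=\frac1{|\log r|}\int_{B\cap\{|\nabla v|>r^{-N}\}}du\wedge d^cv\wedge\omega_r.
\]
Then $dd^cu\wedge dd^cv$ is admissible, and
\[
\lim_{N\to\infty}\limsup_{r\to0}|E_{N,r}(u,v)-D(u,v)|=0,\qquad D(u,v)^2\le D(u,u)D(v,v).
\]
Consequently, \eqref{star} holds for all psh $u\in W^{1,2}$ if and only if
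\[
\lim_{N\to\infty}\limsup_{r\to0}E_{N,r}(v,v)=0.
\]
\end{Thm}
\begin{proof}
For real $1$-forms $a,b$ with $L^2$ coefficients, set
\[
(a,b)_r=\frac1{|\log r|}\int_Ba\wedge b^c\wedge\omega_r,\qquad b^c=\frac{b^{1,0}-b^{0,1}}{2\pi i},
\]
so that $(dv)^c=d^cv$. This is an inner product, with norm $\|\cdot\|_r$, and $|(a,b)_r|\le Cr^{-2}\int_B|a||b|$.

Let $\chi$ be a cutoff function supported in $2B$ and equal to $1$ on $B$, and let $\omega$ be $\beta$ or $\omega_r$. Regularizing $v$ by convolution gives
\[
\int\chi v\,dd^cu\wedge\omega=-\int d(\chi v)\wedge d^cu\wedge\omega.
\]
The case $\omega=\beta$ proves admissibility. The case $\omega=\omega_r$ gives
\begin{equation}\label{e-ibp}
(du,dv)_r=\frac1{\log r}\int_Bv\,dd^cu\wedge\omega_r+o(1),
\end{equation}
uniformly for psh $u,v$ in a bounded subset of $W^{1,2}(2B)$.

Put $a=dv$ and $b_M=dv_{r^M}$. By~\eqref{e-ibp}, \eqref{e-growth} and Theorem~\ref{T-defect},
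\begin{equation}\label{e-lims}
(du,a)_r\to\tau(u,v),\qquad(du,b_M)_r\to\tau(u,v^{[M]}).
\end{equation}
Write $P=\rho_v\cdot\rho_v$ and $P_M=\tau(v,v^{[M]})$, so that $P_M$ increases to $P$. Since $v\le v_{r^M}$, \eqref{e-ibp} also gives $\|b_M\|_r^2\le(b_M,a)_r+o(1)$. Therefore
\begin{equation}\label{e-norms}
\limsup_{r\to0}\|b_M\|_r^2\le P_M,\qquad\limsup_{r\to0}\|a-b_M\|_r^2\le D_M(v,v).
\end{equation}

Let $a_N$ be equal to $a$ on $\{|\nabla v|\le r^{-N}\}$ and to $0$ elsewhere. Thus $E_{N,r}(u,v)=(du,a-a_N)_r$. The Riesz representation gives $\|\nabla(v-v_\delta)\|_{L^1(B)}\le C\delta$ and $|\nabla u_\delta|\le C\delta^{-3}$. Also $\|a-a_N\|_{L^1(B)}\le Cr^N$, because $\nabla v\in L^2$. Hence, as $r\to0$,
\begin{align}
(a_N,a-b_M)_r&\to0&&\text{if }M\ge N+3,\label{e-o1}\\
(du_{r^M},a-a_N)_r&\to0&&\text{if }N\ge3M+3.\label{e-o2}
\end{align}
By~\eqref{e-o1} with $M=N+3$,
\[
\|a_N\|_r^2=(a_N,a)_r\le\|a_N\|_r\|b_M\|_r+o(1).
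\]
So $\limsup_r\|a_N\|_r^2\le P$ for every $N$. Now let $N\ge3M+3$. By~\eqref{e-o2} with $u=v$, we have $(a_N,b_M)_r\to P_M$. With~\eqref{e-norms} this yields $\limsup_r\|a_N-b_M\|_r^2\le P-P_M$. From~\eqref{e-lims} and the Cauchy-Schwarz inequality we get
\[
\limsup_{r\to0}|E_{N,r}(u,v)-D_M(u,v)|\le\sqrt{\tau(u,u)\,(P-P_M)}.
\]
Letting $N\to\infty$ and then $M\to\infty$ proves the first formula.

For $N\ge3M+3$, \eqref{e-o2} also gives
\[
|E_{N,r}(u,v)|\le\|du-du_{r^M}\|_r\,E_{N,r}(v,v)^{1/2}+o(1).
\]
Use~\eqref{e-norms} for $u$, and let $r\to0$, $N\to\infty$ and $M\to\infty$ in turn. This gives $D(u,v)^2\le D(u,u)D(v,v)$. So $D(u,v)$ vanishes for all $u$ exactly when $D(v,v)=0$, which is the last assertion.
\end{proof}

\begin{Remark}
The restriction $u\in W^{1,2}$ is needed in the last assertion. The weight $v=\max\{\log|z_2|,-\sqrt{-\log|z_1|}\}$ of~\cite[Example~8.1]{FJ} has zero residual mass, yet $D(\log|z_1|,v)=1$. For arbitrary $u$, formula~\eqref{e-plane} decides each admissible pair. We do not have a condition on $v$ alone that is necessary and sufficient for~\eqref{star} to hold against all psh $u$.
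\end{Remark}

\section{Sharpness}\label{S-sharp}
A single construction shows that our hypotheses cannot be weakened.

\begin{Thm}\label{T-ex}
Let $n\ge2$, and let $\kappa:(0,1]\to(0,\infty)$ be such that $t^\alpha/\kappa(t)$ is bounded for every $\alpha>0$. There is a weight $\varphi$ on $\C^n$, with zero Lelong number and $(dd^c\varphi)^n\{0\}\ge\frac12$, such that near the origin
\begin{itemize}
\item[(i)] $\nabla\varphi\in L^{2n-2}$;
\item[(ii)] $|e^{\varphi(z)}-e^{\varphi(w)}|\le C\kappa(|z-w|)$;
\item[(iii)] $\int_B(\varphi_\delta-\varphi)\,d\sigma_T=O(\kappa(\delta))$ for each current $T$ of bidimension $(1,1)$.
\end{itemize}
\end{Thm}
All valuations vanish on $\varphi$, whereas $\nu_\varphi(\varphi)>0$. So $\nu_\varphi$ is not an average of valuations, and all the conclusions on the mass in Corollary~\ref{C-zero} fail for $\varphi$.

Following Li and Xia~\cite{LX}, we repeatedly perturb a quadratic map by a small linear term. This halves the Lelong number and keeps the mass. We carry out each step by a compactly supported modification, which a weighted dilation then makes small in Sobolev and H\"older norms.

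\subsection{One step}
Write $z=(z',z_n)$ and, for an integer $A\ge1$,
\[
\phi_A=\log\max\{|z'|,|z_n|^A\}.
\]
This weight has Lelong number $1$ and residual mass $A$. We have $|\nabla\phi_A|=1/|z'|$ where $|z'|>|z_n|^A$, and $|\nabla\phi_A|=A/|z_n|$ where $|z'|<|z_n|^A$. Integrating first in $z'$ shows that
\begin{equation}\label{e-phiA}
\nabla\phi_A\in L^p_{\mathrm{loc}}\qquad\text{for }p<2n-2+2/A.
\end{equation}

\begin{Lemma}\label{L-step}
Let $\theta\in(0,1)$, $c\in(0,1]$, $A'=2^nA$ and $p=2n-2+1/A'$. There are psh functions $\Psi_\lambda$ on $\C^n$, $0<\lambda\le1$, locally Lipschitz outside the origin, with the following properties.
\begin{itemize}
\item[(i)] Near $0$, $\Psi_\lambda=\frac\theta2\,\phi_{A'}\circ\Gamma_\lambda+\mathrm{const}$, for an automorphism $\Gamma_\lambda$ of $\C^n$ fixing $0$.
\item[(ii)] $\Psi_\lambda-\phi_A$ has compact support, which shrinks to $\{0\}$ as $\lambda\to0$.
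\item[(iii)] As $\lambda\to0$, the $L^p$ norm of $\nabla(\Psi_\lambda-\phi_A)$ tends to $0$. So does the H\"older seminorm of exponent $c\theta/2$ of $e^{c\Psi_\lambda}-e^{c\phi_A}$.
\end{itemize}
\end{Lemma}
\begin{proof}
We use a triangular system familiar from the effective Nullstellensatz~\cite{Ko}. Put
\[
F=(z_1^2-z_2,\dots,z_{n-1}^2-z_n),\qquad\Gamma=(F,z_1),\qquad G=\tfrac12\log\max\{|F|,|z_n|^{2A}\}.
\]
Then $\Gamma$ is an automorphism of $\C^n$, and $G$ is finite outside the origin. Modulo the components of $F$ we have $z_n^{2A}\equiv z_1^{A'}$. So $G=\frac12\phi_{A'}\circ\Gamma+O(1)$ near $0$. Moreover $G\le\phi_A+O(1)$ on $\{\phi_A\ge0\}$.

Pick $\theta'\in(\theta,1)$. Choose $C$ and then $C'$ so large that, on the compact set $\{\phi_A=0\}$,
\[
\theta'G+C>\max\{\phi_A,\tfrac\theta2\phi_{A'}\circ\Gamma-C'\}.
\]
Define
\[
\Psi=\begin{cases}\max\{\theta'G+C,\ \frac\theta2\phi_{A'}\circ\Gamma-C'\}&\text{on }\{\phi_A\le0\},\\[2pt]
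\max\{\theta'G+C,\ \phi_A\}&\text{on }\{\phi_A\ge0\}.\end{cases}
\]
It equals $\theta'G+C$ near $\{\phi_A=0\}$, so it is psh. It equals $\phi_A$ outside a compact set because $\theta'<1$. It equals $\frac\theta2\phi_{A'}\circ\Gamma-C'$ near $0$ because $\theta<\theta'$. By~\eqref{e-phiA}, the compactly supported function $f=\Psi-\phi_A$ has gradient in $L^p$. The compactly supported function $g=e^{c\Psi}-e^{c\phi_A}$ is H\"older continuous with exponent $\alpha=c\theta/2$.

Let $S_\lambda(z)=(\lambda^{-A}z',\lambda^{-1}z_n)$, so that $\phi_A\circ S_\lambda+A\log\lambda=\phi_A$. Set $\Psi_\lambda=\Psi\circ S_\lambda+A\log\lambda$. Then (i) holds with $\Gamma_\lambda=\Gamma\circ S_\lambda$, and
\[
\Psi_\lambda-\phi_A=f\circ S_\lambda,\qquad e^{c\Psi_\lambda}-e^{c\phi_A}=\lambda^{cA}g\circ S_\lambda.
\]
This gives~(ii). The map $S_\lambda$ has Lipschitz constant $\lambda^{-A}$ and real Jacobian $\lambda^{-(2n-2)A-2}$. Hence
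\[
\|\nabla(f\circ S_\lambda)\|_p^p\le\lambda^{(2n-2-p)A+2}\|\nabla f\|_p^p=\lambda^{2-2^{-n}}\|\nabla f\|_p^p,
\]
and the H\"older seminorm of $\lambda^{cA}g\circ S_\lambda$ is $O(\lambda^{(c-\alpha)A})$. This gives~(iii).
\end{proof}

\subsection{Proof of Theorem~\ref{T-ex}}
Choose $\theta_j\in(0,1)$ with $\prod_{j\ge0}\theta_j^n\ge\frac12$. Put
\[
A_j=2^{nj},\qquad c_j=2^{-j}\theta_0\cdots\theta_{j-1},\qquad p_j=2n-2+1/A_{j+1}.
\]
We construct weights $\varphi_j$, locally Lipschitz outside the origin, such that near $0$
\begin{equation}\label{e-form}
\varphi_j=c_j\,\phi_{A_j}\circ\Gamma_j+b_j.
\end{equation}
Here $b_j$ is a constant and $\Gamma_j$ is an automorphism fixing $0$. Thus $\varphi_j$ has Lelong number $c_j$ and residual mass $c_j^nA_j\ge\frac12$.

Start with $\varphi_0=\phi_1$ and $r_{-1}=1$. Given $\varphi_j$, choose $r_j\le r_{j-1}/2$ so small that~\eqref{e-form} holds on $B_{r_j}$ and
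\begin{equation}\label{e-rj}
2c_j\log r_j\le\max_{|z|=r_j}\varphi_j\le-j.
\end{equation}
Apply Lemma~\ref{L-step} with $(A,\theta,c)=(A_j,\theta_j,c_j)$, and set
\[
\varphi_{j+1}=\varphi_j+c_j(\Psi_\lambda-\phi_{A_j})\circ\Gamma_j.
\]
For small $\lambda$ the added term has compact support in $B_{r_j}$. Then $\varphi_{j+1}$ is psh and of the form~\eqref{e-form}. Write $h_j=|\nabla(\varphi_{j+1}-\varphi_j)|$ and $g_j=e^{\varphi_{j+1}}-e^{\varphi_j}$. By Lemma~\ref{L-step}~(iii) and the assumption on $\kappa$, we can take $\lambda$ so small that moreover
\begin{gather*}
\|h_j\|_{2n-2}\le2^{-j},\qquad|g_j(z)-g_j(w)|\le2^{-j}\kappa(|z-w|)\quad\text{on }B_{1/2},\\
C(p_j)\,\|h_j\|_{p_j}\,t^{1-(2n-2)/p_j}\le2^{-j}\kappa(t)\quad\text{for }0<t\le1.
\end{gather*}
Here $C(p)$ is the constant of Lemma~\ref{L-trace} for $q=1$.

Outside the origin the sequence $\varphi_j$ is locally stationary. Let $\varphi$ be its limit. It agrees with $\varphi_j$ outside a compact subset of $B_{r_j}$. By~\eqref{e-rj} and the maximum principle for the $\varphi_i$, $i\ge j$, we have $\varphi\le-j$ on $B_{r_j}$. So $\varphi$ extends to a weight with $\varphi(0)=-\infty$. Since $c_j\to0$, the left inequality in~\eqref{e-rj} shows that its Lelong number is zero. By Stokes' theorem,
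\[
\int_{B_{r_j}}(dd^c\varphi)^n=\int_{B_{r_j}}(dd^c\varphi_j)^n\ge\frac12
\]
for all $j$. Hence $(dd^c\varphi)^n\{0\}\ge\frac12$.

Finally, $|\nabla\varphi|\le|\nabla\varphi_0|+\sum h_j$ and $e^\varphi=e^{\varphi_0}+\sum g_j$. The function $e^{\varphi_0}$ is Lipschitz, and $\nabla\varphi_0\in L^{2n-1}_{\mathrm{loc}}$. This gives (i) and~(ii). For~(iii), insert the bound on $|\nabla\varphi|$ in Lemma~\ref{L-trace} and apply H\"older's inequality to each term.\qed

\subsection{The thresholds}
\begin{Cor}\label{C-sharp}
Let $n\ge2$.
\begin{itemize}
\item[(i)] The condition $\nabla\varphi\in L^p$ on a weight $\varphi$ in $\C^n$ forces $\nu_\varphi$ to be an average of valuations if and only if $p>2n-2$. The zero mass conjecture and Demailly's conjecture hold for weights in $W^{1,p}$ in exactly the same range.
\item[(ii)] Let $\kappa>0$ be increasing on $(0,1]$. The condition $|e^{\varphi(z)}-e^{\varphi(w)}|\le C\kappa(|z-w|)$ on a weight forces $\nu_\varphi$ to be an average of valuations if and only if $\limsup_{t\to0}\log\kappa(t)/\log t>0$.
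\item[(iii)] Let $\gamma\ge1$ be decreasing on $(0,1]$. In $\C^2$, finiteness of
\[
\iint_{B\times B}\gamma(|z-w|)\,|z-w|^{-2}\,d\sigma_u\,d\sigma_v
\]
forces~\eqref{star} if and only if $\limsup_{t\to0}\log\gamma(t)/\log(1/t)>0$.
\end{itemize}
\end{Cor}
\begin{proof}
Parts (i) and~(ii) combine Corollaries~\ref{C-av} and~\ref{C-zero} with Theorem~\ref{T-ex}.

In~(iii), if the integral is finite, \eqref{e-riesz} bounds $\int(v_\delta-v)\,d\sigma_u$ on a smaller ball by $C/\gamma(\delta)$. So the pair is moderate when the upper limit is positive. If the upper limit is zero, apply Theorem~\ref{T-ex} with
\[
\kappa(t)=\frac1{\gamma(t/4)\log^2(4/t)},
\]
and take $u=v=\varphi$. By~\eqref{e-riesz} and Theorem~\ref{T-ex}~(iii), the part of the integral where $\delta/4\le|z-w|<\delta/2$ is $O(1/\log^2(4/\delta))$. Summing over $\delta=2^{-i}$ shows that the integral is finite. But~\eqref{star} fails for $u=v=\varphi$.
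\end{proof}

\begin{Example}
Each exponent $p_j>2j-2$ in Theorem~\ref{T-n} is sharp on its own, by a variant of~\cite[Example~8.1]{FJ}. Fix $j\ge2$ and write $x=(z_1,\dots,z_{j-1})$. Take $u_i=\log|x|$ for $i<j$, $u_i=\log|z|$ for $i>j$, and
\[
u_j=\max\{\log|z|,\,-(-\log|x|)^{1/3}\}.
\]
The $u_i$ with $i\ne j$ satisfy the hypotheses of Theorem~\ref{T-n}, and $\nabla u_j\in L^{2j-2}$. The current $T_{j-1}$ is integration on $\{x=0\}$, where $u_j=\log|z|$. So $T_n\{0\}=1$. But $u_j$ has zero Lelong number, so $\langle u_1,\dots,u_n\rangle=0$.
\end{Example}

\end{document}
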